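# Bi-Lipschitz parametrization in the critical Sobolev scale, and a negative answer to Semmes's chord-arc question

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge2$. We show that the graph of $F:\mathbb R^n\to\mathbb R$ is bi-Lipschitz equivalent to $\mathbb R^n$ whenever $\nabla F\in W^{s,n/s}$ for some $0<s\le1$. For $n=2$, $s=1$ this is Toro's theorem. The statement fails at the endpoint $\nabla F\in\mathrm{VMO}$. Consequently, chord-arc surfaces with small constant need not have bi-Lipschitz parametrizations, which answers a question of Semmes. The method also answers a question of David and Vellis on Menger energy, and solves the quasiconformal Jacobian problem for exponentials of critical Sobolev functions.

## 1. Introduction

Balls $B(x,r)$ are closed, $\mathbb B$ is the open unit ball, and $b_B$ is the mean of $b$ over $B$. Matrices carry the operator norm. We write $\Gamma_F$ for the graph of $F$. For $n<p<\infty$ put
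$$[b]_p^p=\iint_{\mathbb R^n\times\mathbb R^n}\frac{|b(x)-b(y)|^p}{|x-y|^{2n}}\,dx\,dy .$$
This is the seminorm of $W^{s,n/s}$ with $s=n/p$. These spaces increase with $p$ and lie in VMO. By Sobolev embedding, $[b]_p\le C\|\nabla b\|_{L^n}$.

### Results

**Theorem A.** *Let $2\le n<p<\infty$, and let $F\in W^{1,1}_{\rm loc}(\mathbb R^n)$ be continuous with $[\nabla F]_p\le K$. Then an $L$-bi-Lipschitz homeomorphism of $\mathbb R^{n+1}$ maps $\Gamma_F$ onto $\mathbb R^n$, where $L=L(n,p,K)$. For small $K$ one can take $L=1+C(n,p)K$. In particular, this applies whenever $\nabla^2F\in L^n(\mathbb R^n)$.*

Let $\Gamma\subset\mathbb R^{n+1}$ be a hypersurface with unit normal $\nu$. Its *chord-arc constant* [S1] is the least $\gamma$ such that, for all $X\in\Gamma$, $r>0$ and $\Delta=\Gamma\cap B(X,r)$,
$$\big(|\nu-\nu_\Delta|\big)_\Delta\le\gamma,\qquad \sup_{Y\in\Delta}|\langle Y-X,\nu_\Delta\rangle|\le\gamma r .$$
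Semmes asked whether a small chord-arc constant guarantees a bi-Lipschitz parametrization; see [S1], [HS, Question 4] and the 2025 survey [DPT]. The answer is no, in every dimension $n\ge2$.

**Theorem B.** *Let $n\ge2$ and $\varepsilon>0$.*

1. *For every $L$ there is $F\in C_c^\infty(\mathbb B)$ with $\|\nabla F\|_{\rm BMO}<\varepsilon$ whose graph over $\mathbb B$ has no $L$-bi-Lipschitz embedding into $\mathbb R^n$.*
2. *There is a continuous, compactly supported $F$ with $\nabla F\in\mathrm{VMO}$ and $\|\nabla F\|_{\rm BMO}<\varepsilon$ such that no nonempty open subset of its graph over $\mathbb B$ has a bi-Lipschitz embedding into $\mathbb R^n$.*

*For small $\varepsilon$, these graphs have chord-arc constant at most $C(n)\varepsilon$.*

Theorem A follows from a Reifenberg theorem in arbitrary codimension. Let $1\le n<N$ and let $\Sigma\subset\mathbb R^N$ be closed. For $x\in\Sigma$ set
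$$\theta(x,r)=\frac1r\min_V\max\Big\{\sup_{y\in\Sigma\cap B(x,r)}d(y,x+V),\ \sup_{y\in(x+V)\cap B(x,r)}d(y,\Sigma)\Big\},$$
where $V$ runs over $n$-dimensional subspaces. Define $\beta(x,r)$ in the same way using only the first supremum. Put
$$\Theta_p(U,R)^p=\sum_{r\in2^{\mathbb Z},\ r\le R}\ \sup_X\sum_{x\in X}\theta(x,r)^p,$$
where $X$ runs over the $r$-separated subsets of $\Sigma\cap U$.

**Theorem C.** *For $1<p<\infty$ there are $\varepsilon_0,C>0$, depending only on $N$ and $p$, with the following property. Suppose $0\in\Sigma$, $R\in2^{\mathbb Z}$, $0<\varepsilon\le\varepsilon_0$ and $\Theta_p(B(0,R),R)\le\varepsilon$. Then there is a $(1+C\varepsilon)$-bi-Lipschitz homeomorphism $\Phi$ of $\mathbb R^N$, fixing $0$, such that $\Sigma$ and $\Phi^{-1}(\mathbb R^n)$ coincide in $B(0,R/64)$. If $\Theta_p(\mathbb R^N,\infty)\le\varepsilon$, one can have $\Phi(\Sigma)=\mathbb R^n$.*

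For a simplex $T$ with vertices $x_0,\dots,x_{n+1}$, let $\mathcal K=\mathcal H^{n+1}(T)/(\operatorname{diam}T)^{n+2}$. The Menger energy $\mathcal E_q(\Sigma)$ is the integral of $\mathcal K^q$ over $\Sigma^{n+2}$, with $\mathcal H^n$ in each variable.

**Corollary D.** *Let $\Sigma\subset\mathbb R^N$ be a compact, linearly locally contractible $n$-manifold without boundary, with $\mathcal E_{n(n+2)}(\Sigma)<\infty$. Then for every $\eta>0$, each point of $\Sigma$ has a neighbourhood that is $(1+\eta)$-bi-Lipschitz equivalent to an open subset of $\mathbb R^n$.*

**Theorem E.** *Let $2\le n<p<\infty$, $[u]_p<\infty$ and $K>1$. There is a $K$-quasiconformal map $f:\mathbb R^n\to\mathbb R^n$ with $C^{-1}e^{nu}\le J_f\le Ce^{nu}$ a.e., where $C=C(n,p,K,[u]_p)$.*

### Previous results

For $n=2$, Toro [T1] proved that $W^{2,2}$ graphs are Lipschitz manifolds. Müller and Šverák [MS] gave a conformal proof, and Bi and Zhou [BZ] treated 2-varifolds with $L^2$ mean curvature.

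In general dimension, Toro [T2] and David and Toro [DT] obtain bi-Lipschitz parametrizations from uniform bounds on square sums such as $\sum_k\beta(x,2^{-k})^2$. Such bounds can fail for $W^{2,n}$ graphs when $n\ge3$. The new content of Theorem C is that $p$ may exceed $2$. Heinonen and Keith [HK] give a different criterion, which requires a coframe with bounded exterior derivative. To my knowledge, Theorem A was known only for $W^{2,2}(\mathbb R^2)$.

Semmes [S1] constructed Sobolev parametrizations of chord-arc surfaces with small constant, and quasisymmetric ones when $n=2$. Well-behaved surfaces without bi-Lipschitz parametrizations were found by Semmes [S2] in higher dimensions and by Bishop [Bi] for $n=2$. Those results do not assert a small chord-arc constant.

David and Vellis [DV] proved $C^{1,\alpha}$ regularity for $q>n(n+2)$ and gave counterexamples to parametrization for $q<n(n+2)$. They asked whether quasisymmetric, or even bi-Lipschitz, charts exist at the critical exponent. Corollary D answers this.

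For weights of critical Sobolev type, Bonk, Heinonen and Saksman [BHS1] obtained quasiconformal Jacobians in the plane. For $n\ge3$, to my knowledge, only the necessary strong $A_\infty$ condition was known for this class [BHS1, Co]. Logarithmic potentials of measures were treated in [BHS2, W].

### Method

Our splitting into a smooth part and a small part follows Baisón, Clop and Orobitg [BCO]. They show that a planar quasiconformal map $\phi$ with Beltrami coefficient in $W^{s,2/s}$, $s>1/2$, has $\log\partial\phi\in W^{s,2/s}$. They work with the logarithm of the derivative, for which the problem is linear. They bound the commutator of a symbol with a derivative by the critical seminorm of the symbol, so that it becomes small once a smooth part is removed.

For the positive results, we prescribe the logarithm of the derivative (a rotation in §3, a dilation in §6) and look for the map. This requires an $L^\infty$ estimate. We use the circulation inequality of Bourgain, Brezis and Mironescu [BBM], which we prove in the form we need by Van Schaftingen's slicing argument [VS].

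Theorem B uses Bishop's idea [Bi] that a very thin carpet can contain short curves in every quasiconformal image. We combine it with a lacunary series.

## 2. Approximate primitives

For a continuous scalar or matrix function $A$ on $\mathbb R^N$ and $1<p<\infty$, put
$$h_i(t)=\sup_{x\ne y,\ x_i=y_i=t}\frac{|A(x)-A(y)|}{|x-y|^{1/p}},\qquad \langle A\rangle_p=\sum_{i=1}^N\|h_i\|_{L^p(\mathbb R)} .$$

**Lemma 1.** *If $A:\mathbb R^N\to\mathbb R^{N\times N}$ is continuous and $\langle A\rangle_p<\infty$, there is a locally Lipschitz $f$ with $f(0)=0$ and $|Df-A|\le N\langle A\rangle_p$ a.e.*

*Proof.* Let $(a_1,\dots,a_N)$ be a row of $A$, let $\alpha=\sum a_i\,dx_i$, and let $\kappa=\langle A\rangle_p$.

Let $\gamma$ be a closed polygon of length $\ell$. For all but finitely many $t$, it crosses $\{x_i=t\}$ an even number $2m(t)$ of times, alternately upwards and downwards. Pair each upward crossing $y_k$ with the next crossing $z_k$. Then $\sum_k|y_k-z_k|\le\ell$ and $\int m\,dt\le\ell$. Two applications of Hölder's inequality give
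$$\Big|\int_\gamma a_i\,dx_i\Big|=\Big|\int\sum_k\big(a_i(y_k)-a_i(z_k)\big)dt\Big|\le\ell^{1/p}\!\int h_i\,m^{1-1/p}dt\le\|h_i\|_p\,\ell .$$
Hence $|\int_\gamma\alpha|\le\kappa\ell$.

Let $g(x)$ be the infimum of $\int_\gamma\alpha+\kappa\,\mathrm{length}(\gamma)$ over polygons from $0$ to $x$. Closing $\gamma$ with the segment $[x,0]$ shows that $g$ is finite and $g(0)=0$. Appending a segment shows that
$$\Big|g(y)-g(x)-\int_{[x,y]}\alpha\Big|\le\kappa|x-y| .$$
So $g$ is locally Lipschitz and $|dg-\alpha|\le\kappa$ a.e. Do this for each row. ∎

**Lemma 2.** *Let $\mathcal B$ be a countable family of balls with dyadic radii $r_B$, and let $a_B\ge0$. Put $a_j(x)=\sup\{a_B:x\in B,\ r_B=2^{-j}\}$, with $\sup\emptyset=0$. If*
$$|A(x)-A(y)|\le\sum_j\big(a_j(x)+a_j(y)\big)\min(1,2^j|x-y|)$$
*for all $x,y$, then $\langle A\rangle_p^p\le C(N,p)\sum_Ba_B^p$.*

*Proof.* Let $H_i(t)^p$ be the sum of $a_B^p/r_B$ over the balls meeting $\{x_i=t\}$. Then $\int H_i^p=2\sum a_B^p$ and $a_j(x)\le2^{-j/p}H_i(x_i)$. Since $\sum_j2^{-j/p}\min(1,2^jd)\le Cd^{1/p}$, we get $h_i\le CH_i$. ∎

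Write $\operatorname{osc}_p(b,B)=\big((|b-b_B|^p)_B\big)^{1/p}$. Suppose $\mathcal B$ is a family of balls in $\mathbb R^n$ with dyadic radii and bounded overlap at each radius. Then $\sum_{B\ni x,y}r_B^{-2n}\le C|x-y|^{-2n}$, so
$$\sum_{B\in\mathcal B}\operatorname{osc}_p(b,B)^p\le C[b]_p^p. \tag{1}$$

Choose $\mathcal B$ so that every ball of radius $2^{-j-1}$ lies in a member of radius $2^{-j}$. For continuous $u$, telescope the means of $u$ over dyadic balls centred at $x$ and at $y$, starting from radius comparable to $|x-y|$. This verifies the hypothesis of Lemma 2 with $a_B=C\operatorname{osc}_p(u,B)$. Thus
$$\langle u\rangle_p\le C[u]_p. \tag{2}$$

**Lemma 3.** *Let $O:\mathbb R^N\to O(N)$ be continuous, and let $f$ be locally Lipschitz with $|Df-O|\le\eta$ a.e., where $0<\eta\le1/4$. Then $f$ is a $(1+4\eta)$-bi-Lipschitz homeomorphism of $\mathbb R^N$.*

*Proof.* Near any $x$, the map $y\mapsto f(y)-O(x)y$ is $2\eta$-Lipschitz. So $f$ is a local homeomorphism whose local inverses are $(1-2\eta)^{-1}$-Lipschitz. By the Hadamard–John global inverse theorem [J], such a map is a homeomorphism of $\mathbb R^N$. The local bounds for $f$ and $f^{-1}$ become global along segments. ∎

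The next lemma is a quantitative splitting into a smooth part and a small part.

**Lemma 4.** *If $[b]_p\le K$ and $\varepsilon>0$, then $b=b_0+b_1$ with $b_0$ smooth, $\|b_0\|_\infty\le C(n,p,K,\varepsilon)$ and $[b_1]_{2p}\le\varepsilon$. If $b$ is a gradient, so is $b_0$.*

*Proof.* Let $\Delta_j$ be homogeneous Littlewood–Paley projections, and let $c_j=2^{jn/p}\|\Delta_jb\|_p$. The standard characterization of $\dot B^{n/p}_{p,p}$ gives $\|(c_j)\|_{\ell^p}\simeq[b]_p$. By Bernstein's inequality,
$$\|\Delta_jb\|_\infty+2^{jn/(2p)}\|\Delta_jb\|_{2p}\le Cc_j .$$
Let $b_0$ be the finite sum $\sum_{c_j>\delta}\Delta_jb$. Then $\|b_0\|_\infty\le C\delta^{1-p}K^p$ and
$$[b-b_0]_{2p}^{2p}\le C\sum_{c_j\le\delta}c_j^{2p}\le C\delta^pK^p .$$
Take $\delta$ small. The last assertion holds because convolution preserves curl-free fields. ∎

## 3. Proof of Theorem C

Rescale so that $R=64$. Let $S=\Sigma\cap B(0,20)$ and $r_j=2^{-j}$ for $j\ge0$. Let $\pi$ be the orthogonal projection onto $\mathbb R^n$.

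**Step 1: approximating planes.** Let $X_j$ be a maximal $r_j$-separated subset of $S$, with $0\in X_0$. For $z\in X_j$ put $\theta_{j,z}=\theta(z,64r_j)$. Let $P_{j,z}$ be the orthogonal projection onto a minimizing subspace $V_{j,z}$. Since $X_j$ is a union of boundedly many $64r_j$-separated sets,
$$\theta_{j,z}\le\varepsilon,\qquad\sum_{j,z}\theta_{j,z}^p\le C\varepsilon^p. \tag{3}$$
If $|j-j'|\le1$ and $|z-z'|\le20r_j$, then
$$|P_{j,z}-P_{j',z'}|\le C(\theta_{j,z}+\theta_{j',z'}). \tag{4}$$
Indeed, for a unit vector $v\in V_{j,z}$ there is $y\in\Sigma$ within $64\theta_{j,z}r_j$ of $z+r_jv$. Both $y$ and $z$ lie within $64\theta_{j',z'}r_{j'}$ of $z'+V_{j',z'}$. This bounds $d(v,V_{j',z'})$, which suffices because the subspaces have equal dimension.

Rotate so that $P_{0,0}=\pi$. By (4), we may redefine $P_{0,z}=\pi$ and $\theta_{0,z}=\varepsilon$ for all $z\in X_0$, and (3) and (4) remain true.

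On $U_j=\{x:d(x,S)<2r_j\}$ take a smooth partition of unity $\varphi_{j,z}$, supported in $B(z,4r_j)$, with $|\nabla\varphi_{j,z}|\le C/r_j$. The matrix $\sum_z\varphi_{j,z}(x)P_{j,z}$ is within $C\varepsilon$ of a rank $n$ orthogonal projection. Let $P_j(x)$ be its spectral projection for the eigenvalues above $1/2$. This is a smooth function of the matrix, with bounded derivative. Note that $P_0=\pi$.

**Step 2: a field of rotations.** For orthogonal projections $P,Q$, the matrix
$$T=PQ+(I-P)(I-Q)=I+(2P-I)(Q-P)$$
satisfies $TQ=PT$. Hence $T^{\mathsf T}T$ commutes with $Q$. When $|P-Q|<1$, the orthogonal matrix $\operatorname{pol}(T)=T(T^{\mathsf T}T)^{-1/2}$ therefore satisfies $\operatorname{pol}(T)Q=P\operatorname{pol}(T)$.

Choose cutoffs $\xi_j\in C_c^\infty(U_{j+1};[0,1])$ with $\xi_j=1$ on $S$ and $|\nabla\xi_j|\le C/r_j$. Define on all of $\mathbb R^N$
$$R_j=\operatorname{pol}\big(I+\xi_j(2P_j-I)(P_{j+1}-P_j)\big),\qquad O_k=R_0R_1\cdots R_{k-1}.$$
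On $S$ we have $R_jP_{j+1}=P_jR_j$, and so
$$O_kP_k=\pi O_k\quad\text{on }S. \tag{5}$$

Let $b_j(x)=\max\{\theta_{j,z}:z\in X_j,\ |x-z|\le8r_j\}$, or $0$ if there is no such $z$. By (4) and $\sum_z\nabla\varphi_{j,z}=0$, the quantities $|P_{j+1}-P_j|$, $r_j|\nabla P_j|$ and $r_j|\nabla P_{j+1}|$ are at most $C(b_j(x)+b_{j+1}(x))$ on $U_{j+1}\cap B(x,r_j)$. Therefore
$$|R_j-I|+r_j|\nabla R_j|\le C\big(b_j(x)+b_{j+1}(x)\big)\quad\text{on }B(x,r_j).$$
All the factors $R_j$ are orthogonal. It follows that $|\nabla O_k|\le C\varepsilon/r_k$ and
$$|O_k(x)-O_k(y)|\le\sum_j|R_j(x)-R_j(y)|\le C\sum_j\big(b_j(x)+b_j(y)\big)\min\Big(1,\frac{|x-y|}{r_j}\Big).$$
Lemma 2, applied to the balls $B(z,8r_j)$, and (3) give $\langle O_k\rangle_p\le C\varepsilon$, uniformly in $k$.

By Lemmas 1 and 3, there are $(1+C\varepsilon)$-bi-Lipschitz homeomorphisms $f_k$ of $\mathbb R^N$ with $f_k(0)=0$ and $|Df_k-O_k|\le C\varepsilon$. A subsequence converges locally uniformly to a $(1+C\varepsilon)$-bi-Lipschitz homeomorphism $f$. Put $Z=f(\Sigma)$.

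**Step 3: moving horizontally in $Z$.** We claim:

$(*)$ *If $\zeta\in Z\cap B(0,5)$ and $w\in\mathbb R^n$ with $|w|\le10$, there is $\zeta'\in Z$ with $\pi\zeta'=\pi\zeta+w$ and $|\zeta'-\zeta-w|\le C\varepsilon|w|$.*

First let $x\in S$, $k\ge1$, and $v\in\mathbb R^n$ with $|v|=r_k$. By (5), $O_k(x)^{-1}v$ lies in the range of $P_k(x)$. Take $z\in X_k$ with $|x-z|\le r_k$. Then $x+O_k(x)^{-1}v$ is within $C\varepsilon r_k$ of $z+V_{k,z}$, hence within $C\varepsilon r_k$ of some $x'\in\Sigma$. Since $|Df_k-O_k(x)|\le C\varepsilon$ on $B(x,2r_k)$,
$$|f_k(x')-f_k(x)-v|\le C\varepsilon r_k. \tag{6}$$

Now start at $x_0=f^{-1}(\zeta)$, with target $\pi f_k(x_0)+w$. As long as $\pi f_k(x_i)$ is farther than $r_k$ from the target, apply (6) with $v$ pointing towards the target, and call the new point $x_{i+1}$.

Each step reduces the distance to the target by at least $(1-C\varepsilon)r_k$. So there are at most $(1+C\varepsilon)|w|/r_k$ steps. All the $x_i$ satisfy $|x_i|\le15(1+C\varepsilon)$, so they stay in $S$. The total change of $(I-\pi)f_k$ is at most $C\varepsilon|w|$. Letting $k\to\infty$ and using compactness of $S$ proves $(*)$.

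**Step 4: $Z$ is a graph.** Suppose $\zeta,\zeta_{n+1}\in Z\cap B(0,5)$ have the same projection and $d=|\zeta-\zeta_{n+1}|>0$. By $(*)$ there are $\zeta_i\in Z$ with $|\zeta_i-\zeta-de_i|\le C\varepsilon d$ for $1\le i\le n$. The $n+1$ vectors $(\zeta_i-\zeta)/d$ are orthonormal up to an error $C\varepsilon$. By polarization, so are the vectors $(f^{-1}\zeta_i-f^{-1}\zeta)/d$.

But $\theta(f^{-1}\zeta,r)\le\varepsilon$ for the dyadic $r\in[2d,4d)$. So these $n+1$ vectors lie within $4\varepsilon$ of an $n$-dimensional subspace. This is impossible for small $\varepsilon$.

Together with $(*)$ for $\zeta=0$, this shows that over each $w\in\mathbb R^n$ with $|w|\le4$ there is exactly one point $(w,g(w))$ of $Z\cap B(0,5)$, and that $|g(w)|\le C\varepsilon|w|$. By $(*)$ again, $g$ is $C\varepsilon$-Lipschitz. Extend $g$ to $\mathbb R^n$ with the same constant. Let $\Phi$ be $f$ followed by $(w,y)\mapsto(w,y-g(w))$. For $|x|\le1$ we have $x\in\Sigma$ if and only if $\Phi(x)\in\mathbb R^n$.

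For the global statement, let $R\to\infty$ and apply the Arzelà–Ascoli theorem to the maps $\Phi$ and their inverses. ∎

## 4. Graphs and Menger energy

**Lemma 5.** *Let $F\in W^{1,p}_{\rm loc}(\mathbb R^n)$ with $p>n$, and let $X=(x,F(x))$. Let $B\supset B(x,2r)$ be a ball of radius $4r$. Put*
$$A=(\nabla F)_B,\quad M=\sqrt{1+|A|^2},\quad \nu_A=(-A,1)/M,\quad \omega=\operatorname{osc}_p(\nabla F,B).$$
*If $\omega\le c(n,p)$, then $\theta(X,r)\le C\omega/M$. Moreover, with $\Delta=\Gamma_F\cap B(X,r)$,*
$$\big|\mathcal H^n(\Delta)-|\mathbb B|r^n\big|+\int_\Delta|\nu-\nu_A|\,d\mathcal H^n\le C\omega r^n,\qquad\sup_{Y\in\Delta}|\langle Y-X,\nu_A\rangle|\le C\omega r .$$

*Proof.* Let $\Pi$ be the hyperplane through $X$ with normal $\nu_A$. Morrey's inequality gives
$$|F(y)-F(x)-A\cdot(y-x)|\le C_0\omega r\quad\text{on }B. \tag{7}$$
So the graph over $B$ lies within $C_0\omega r/M$ of $\Pi$. If $q\in\Pi\cap B(X,r)$, the points $q\pm(2C_0\omega r/M)\nu_A$ lie over $B$ and on opposite sides of $\Gamma_F$. The segment between them therefore meets $\Gamma_F$. This proves the first and last estimates.

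By (7), the projection $D$ of $\Delta$ to $\mathbb R^n$ lies between the projections of the two discs $\Pi\cap B(X,(1\pm C_0\omega)r)$. Hence $M|D|=(1+O(\omega))|\mathbb B|r^n$. The area element $J=\sqrt{1+|\nabla F|^2}$ satisfies
$$|J-M|\le|\nabla F-A|,\qquad J|\nu-\nu_A|\le2|\nabla F-A| .$$
Integrate over $D$, using the area formula, which holds because $p>n$. ∎

By the John–Nirenberg inequality, $\omega\le C\|\nabla F\|_{\rm BMO}$. So Lemma 5 with $p=2n$ proves the last assertion of Theorem B.

**Proof of Theorem A.** Suppose first that $K$ is small. For each dyadic $r$, cover $\mathbb R^n$ by balls $B(z,r)$ with $r$-separated centres. Apply Lemma 5 with $B=B(z,4r)$, which is allowed by (1).

By (7), the graph over $B(z,r)$ lies in a cylinder of height $CM_Br$. Any $r$-separated subset of it has at most $CM_B$ points. Hence, by (1),
$$\Theta_p(\mathbb R^{n+1},\infty)^p\le C\sum_BM_B^{1-p}\operatorname{osc}_p(\nabla F,B)^p\le CK^p,$$
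and Theorem C applies.

For general $K$, Lemma 4 gives $F=F_0+F_1$, where $\operatorname{Lip}F_0\le C(n,p,K)$ and $[\nabla F_1]_{2p}$ is small enough for the first case. The shear $(x,t)\mapsto(x,t-F_0(x))$ is $(1+\operatorname{Lip}F_0)$-bi-Lipschitz and maps $\Gamma_F$ onto $\Gamma_{F_1}$. ∎

**Proof of Corollary D.** We use two known facts about compact linearly locally contractible $n$-manifolds in $\mathbb R^N$. For $x\in\Sigma$ and small $r$, with constants depending on $\Sigma$:

- $\mathcal H^n(\Sigma\cap B(x,r))\ge cr^n$, by [Ki];
- $\theta(x,r)\le C\beta(x,2r)$, by [DV, Theorem 1.3].

The following is a single-scale version of an estimate of Kolasiński [Ko]. Suppose $\beta=\beta(x,r)>0$. Take $x_0=x$ and $x_1\in\Sigma$ with $|x_1-x|=r$. For $1\le i\le n$, choose $x_{i+1}\in\Sigma\cap B(x,r)$ at distance at least $\beta r$ from the affine span of $x_0,\dots,x_i$. The resulting simplex has volume at least $\beta^nr^{n+1}/(n+1)!$.

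Moving each vertex by at most $c\beta^nr$ preserves half of this volume. So $\mathcal K\ge c\beta^n/r$ on a set of tuples of measure at least $c(\beta^nr)^{n(n+2)}$. With $p=2n^2(n+2)$ we obtain
$$\beta(x,r)^p\le C\int_{T(x,r)}\mathcal K^{n(n+2)},$$
where $T(x,r)$ is the set of tuples in $\Sigma\cap B(x,2r)$ of diameter at least $r/2$.

As $r$ runs over dyadic numbers and $x$ over an $r$-separated set, the sets $T(x,2r)$ have bounded overlap. Thus, for $y\in\Sigma$,
$$\Theta_p(B(y,R),R)^p\le C\,\mathcal E_{n(n+2)}(\Sigma\cap B(y,5R)).$$
The right side tends to $0$ as $R\to0$. Apply Theorem C. ∎

## 5. Proof of Theorem B

We first build sets of very small density into which any curve can be pushed with almost no increase in length, when length is measured in any bi-Lipschitz chart. We then corrugate the graph over these sets. Their small density keeps the BMO norm small, while the corrugations make the curves in them long.

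We use the following consequence of invariance of domain. If $f:B(x,r)\to\mathbb R^n$ is continuous and $|f(y)-f(z)|\ge|y-z|/\Lambda$, then
$$f(B(x,r))\supset B(f(x),r/\Lambda). \tag{8}$$

### 5.1 Avoiding small holes

**Lemma 6.** *Let $Y\subset\mathbb R^n$ be $\rho$-separated and let $0<s<1/100$. Let $H$ be the union of the open balls of radius $s\rho$ centred on $Y$. Any $a,b\notin H$ can be joined outside $H$ by a curve that stays within $2\rho$ of $[a,b]$ and has length at most*
$$(1+Cs^{n+1})|a-b|+C\rho,\qquad C=C(n).$$

*Proof.* Assume $\rho=1$ and $d=|a-b|>0$. Consider the translates $[a,b]+v$ with $v\perp b-a$ and $|v|\le1$. At most $C(d+1)$ of the balls meet any of them. Each ball is met for a proportion at most $s^{n-1}$ of the vectors $v$. So some translate $I$ meets at most $Cs^{n-1}(d+1)$ balls.

Consider such a ball whose centre $y$ is at distance at least $1/2$ from the ends of $I$. Let $y'$ be the point of $I$ nearest to $y$. Replace the subsegment of length $1/2$ centred at $y'$ by the other two sides of an isosceles triangle of height $4s$ over it.

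These sides stay farther than $2s$ from $y'$ and lie in $B(y,1/3)$. Hence they miss $H$, and different replacements do not interfere. Each replacement adds at most $64s^2$ to the length.

Join $a$ and $b$ to the ends of $I$ by segments. The curve now meets only balls centred within distance $2$ of $a$ or $b$, and there are boundedly many of these. For each one, replace the part of the curve between its first and last visits to the closed ball by a shortest arc on the boundary sphere. This uses $n\ge2$. ∎

The holes can remove a proportion of order $s^n$ of the volume, but they cost only $s^{n+1}$ in length. We now iterate this gain.

Fix $\Lambda\ge1$. Write $\ell_f(\gamma)$ for the length of $f\circ\gamma$, and $N_\delta(E)$ for the closed $\delta$-neighbourhood of $E$.

**Definition.** A set $E\subset\mathbb R^n$ is *$(\delta,\eta)$-passable* if the following holds. For every rectifiable $\gamma:[0,1]\to\mathbb R^n$, every open $\Omega\supset N_\delta(\gamma)$ and every $\Lambda$-bi-Lipschitz embedding $f:\Omega\to\mathbb R^n$, there is a curve $\tilde\gamma:[0,1]\to E$ with
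$$\|\tilde\gamma-\gamma\|_\infty\le\delta,\qquad1+\ell_f(\tilde\gamma)\le e^\eta\big(1+\ell_f(\gamma)\big).$$

Suppose $E_j$ is $(\delta_j,\eta_j)$-passable for $1\le j\le m$, and put $d_j=\sum_{i>j}\delta_i$. Applying the definition $m$ times shows that
$$\bigcap_jN_{d_j}(E_j)\ \text{ is }\ \Big(\sum\delta_j,\sum\eta_j\Big)\text{-passable}. \tag{9}$$

**Lemma 7.** *Let $0<\sigma<1/(100\Lambda^2)$ and $\delta>0$. For all sufficiently small $\rho$, the set*
$$G(\rho,\sigma)=\{x:d(x,\rho\mathbb Z^n)\ge\sigma\rho\}$$
*is $(\delta,C_1\sigma^{n+1})$-passable, where $C_1=C_1(n,\Lambda)$.*

*Proof.* Take $\gamma,\Omega,f$ as in the definition. Put $\ell=\ell_f(\gamma)$ and $h=\delta/(10\Lambda)$. The set $Y=f(\Omega\cap\rho\mathbb Z^n)$ is $(\rho/\Lambda)$-separated. We use Lemma 6 with $s=\Lambda^2\sigma$, so that the balls forming $H$ have radius $\Lambda\sigma\rho$.

Divide $f\circ\gamma$ into at most $1+\ell/h$ arcs of length at most $h$. Move each division point, including the two ends, out of $H$ by a distance at most $\rho$. Join consecutive points using Lemma 6. Parametrizing the new arcs on the same intervals as the old ones gives a curve $c$ outside $H$ with
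$$\|c-f\circ\gamma\|_\infty\le2h+C\rho,\qquad\mathrm{length}(c)\le(1+Cs^{n+1})\ell+C\rho(1+\ell/h).$$

For small $\rho$, independently of $f$ and $\gamma$, the first bound is at most $\delta/(2\Lambda)$ and the last term is at most $\sigma^{n+1}(1+\ell)$. By (8), $\tilde\gamma=f^{-1}\circ c$ is defined and lies within $\delta/2$ of $\gamma$. It satisfies the required length bound.

Finally, assume $\sigma\rho<\delta/2$. If $|\tilde\gamma(t)-z|<\sigma\rho$ for some $z\in\rho\mathbb Z^n$, then $z\in\Omega$ and $c(t)\in H$, a contradiction. So $\tilde\gamma$ lies in $G(\rho,\sigma)$. ∎

**Lemma 8.** *For all $\delta,\eta>0$ there are a $(\delta,\eta)$-passable set $E$ and a smooth $\chi:\mathbb R^n\to[0,1]$ such that $\chi=1$ on $N_d(E)$ for some $d>0$, and $\chi_B\le\eta$ for every ball $B$ of radius at least $\delta$.*

*Proof.* For small $\sigma$, let $g:\mathbb R^n\to[0,1]$ be smooth and $\mathbb Z^n$-periodic, with $g=0$ within $\sigma/4$ of $\mathbb Z^n$ and $g=1$ on $G(1,\sigma/3)$. Its mean satisfies $\bar g\le1-c\sigma^n$. Let $m=\lceil\sigma^{-n-1/2}\rceil$. As $\sigma\to0$, both $\bar g^{\,m}$ and $m\sigma^{n+1}$ tend to $0$. Given $\tau>0$, fix $\sigma$ so that
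$$\bar g^{\,m}<\tau,\qquad mC_1\sigma^{n+1}\le\eta .$$

Put $\delta_1=\delta/2$. Given $\delta_j$, choose $\rho_j$ with $\delta/\rho_j\in\mathbb N$ so small that $G(\rho_j,\sigma)$ is $(\delta_j,C_1\sigma^{n+1})$-passable. Then put $\delta_{j+1}=\min(\delta_j/2,\sigma\rho_j/4)$. Define
$$E=\bigcap_{j=1}^mG(\rho_j,\sigma/2),\qquad\chi(x)=\prod_{j=1}^mg(x/\rho_j).$$
By (9), $E$ is $(\delta,\eta)$-passable. Also $\chi=1$ on $N_d(E)$ for $d=\sigma\min_j\rho_j/6$.

The functions $g(\cdot/\rho)$ converge weakly to $\bar g$ as $\rho\to0$. By taking each $\rho_j$ small enough in turn, we can therefore also make the mean of $\chi$ over $[0,\delta]^n$ less than $\tau$. Since $\chi$ is $\delta\mathbb Z^n$-periodic, $\chi_B\le C(n)\tau$ for balls of radius at least $\delta$. Take $\tau=\eta/C(n)$. ∎

### 5.2 Proof of part 1

Let $L\ge1$, $0<a<\min(1,\varepsilon/9)$ and $t=1/(4L^2)$. Let $k$ be a large integer, to be chosen depending only on $a$ and $L$. We use §5.1 with $\Lambda=L(1+2k)$. Fix $\psi\in C_c^\infty(\mathbb B;[0,1])$ with $\psi=1$ on $B(0,1/2)$.

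We take
$$F=\sum_{j=1}^kw_j,\qquad w_j(x)=\frac a{\lambda_j}\,\psi(x)\chi_j(x)\sin(\lambda_jx_1).$$
Starting from $\delta_1=t/8$, the parameters are chosen in the following order for $j=1,\dots,k$.

- Take $E_j$ and $\chi_j$ from Lemma 8 with $(\delta,\eta)=(\delta_j,1/k)$.
- Take $\lambda_j\in(4\pi/t)\mathbb N$, with $\lambda_j\ge3\lambda_{j-1}$ if $j>1$, so large that $|\nabla w_j|\le a(\chi_j+1/k)$.
- Take $\delta_{j+1}\le\delta_j/2$ so small that $\chi_j=1$ on $N_{2\delta_{j+1}}(E_j)$, and that $\nabla(w_1+\dots+w_j)$ oscillates by at most $a$ on every ball of radius $\delta_{j+1}$.

**The BMO norm.** Let $B$ have radius $r$. Let $j\le k$ be the largest index with $\delta_j>r$, or $j=0$ if there is none. Then:

- $\sum_{i<j}\nabla w_i$ oscillates by at most $a$ on $B$;
- $|\nabla w_j|\le2a$, if $j\ge1$;
- for each $i>j$, the mean of $|\nabla w_i|$ over $B$ is at most $2a/k$.

Hence $\|\nabla F\|_{\rm BMO}\le a+4a+4a<\varepsilon$.

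**There is no embedding.** Suppose $\Phi$ is an $L$-bi-Lipschitz embedding into $\mathbb R^n$ of the graph over $\mathbb B$. Put $f(x)=\Phi(x,F(x))$. Since $\operatorname{Lip}F\le2k$, the map $f$ is $\Lambda$-bi-Lipschitz. It also satisfies $|f(x)-f(y)|\ge|x-y|/L$.

We have $F(0)=F(te_1)=0$, so $|f(te_1)-f(0)|\le Lt=1/(4L)$. By (8), the segment $[f(0),f(te_1)]$ is the image of a curve $\gamma$ in $B(0,1/4)$ from $0$ to $te_1$. Clearly $\ell_f(\gamma)\le1$.

By (9), the set $\{\chi_1=\dots=\chi_k=1\}$ is $(t/4,1)$-passable. So it contains a curve $\tilde\gamma$ with $\|\tilde\gamma-\gamma\|_\infty\le t/4$ and $\ell_f(\tilde\gamma)\le2e-1<5$. The lift of $\tilde\gamma$ to $\Gamma_F$ has length at most $5L$.

On the other hand, $\tilde\gamma$ lies in $B(0,1/2)$. Along it, $F(x)=W(x_1)$, where
$$W(s)=a\sum_{j=1}^k\lambda_j^{-1}\sin(\lambda_js).$$
The first coordinate of $\tilde\gamma$ crosses the interval $[t/4,3t/4]$. So the length of the lift is at least the variation of $W$ on that interval, which is a full period of $W$. The $L^1$ and $L^2$ means of a lacunary trigonometric sum of ratio at least $3$ are comparable, with absolute constants [Z, Chapter V]. Therefore
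$$5L\ge a\int_{t/4}^{3t/4}\Big|\sum_{j=1}^k\cos(\lambda_js)\Big|\,ds\ge c\,a\,t\sqrt k .$$
This is false once $k>(5L/(c\,a\,t))^2$. ∎

### 5.3 Proof of part 2

Let $\mathcal X$ be the closure of $C_c^\infty(\mathbb B)$ in the norm $\|F\|_\infty+\|\nabla F\|_{L^1}+\|\nabla F\|_{\rm BMO}$. It is a Banach space of continuous, compactly supported functions with gradient in VMO.

Let $D\subset\mathbb B$ be an open ball with rational centre and radius, and let $L\in\mathbb N$. Let $\mathcal X_{D,L}$ be the set of $F\in\mathcal X$ whose graph over $D$ has an $L$-bi-Lipschitz embedding into $\mathbb R^n$.

This set is closed. Indeed, if $F_i\to F$ and $\Phi_i$ are such embeddings, the maps $x\mapsto\Phi_i(x,F_i(x))$ are equicontinuous. After translations, a subsequence converges, and its limit defines an $L$-bi-Lipschitz embedding of the graph of $F$ over $D$.

Suppose $\mathcal X_{D,L}$ had nonempty interior. Then it would contain a neighbourhood of a smooth $F_0$. Put $L'=L(1+\operatorname{Lip}F_0)$. Take $G$ from part 1 for the constant $L'$, with $\|\nabla G\|_{\rm BMO}$ sufficiently small. Let $x_0$ be the centre of $D$ and put $G_\rho(x)=\rho\,G((x-x_0)/\rho)$.

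For small $\rho$ we have $F_0+G_\rho\in\mathcal X_{D,L}$ and $B(x_0,\rho)\subset D$. Composing with the shear by $F_0$ and rescaling gives an $L'$-bi-Lipschitz embedding of the graph of $G$ over $\mathbb B$. This contradicts the choice of $G$.

By Baire's theorem, the complement of $\bigcup_{D,L}\mathcal X_{D,L}$ is dense in $\mathcal X$. Any element of it with norm less than $\varepsilon$ proves part 2. ∎

## 6. Proof of Theorem E

By Lemma 4, after replacing $p$ by $2p$, it suffices to prove the following. *If $[u]_p\le\varepsilon$ and $\varepsilon>0$ is small, there is a quasiconformal $f$ with*
$$|Df-e^uI|\le C\varepsilon e^u\quad\text{a.e.} \tag{10}$$

We use a discrete flow, in the spirit of [BHS2]. We also use the quasiconformal invariance of the critical seminorm [KYZ]: if $g$ is a $2$-quasiconformal homeomorphism of $\mathbb R^n$, then $[u\circ g]_p\le C(n,p)[u]_p$.

First let $u$ be bounded and continuous. Let $m>2(\|u\|_\infty+1)$ be an integer, and let $\eta=C_2\varepsilon$ with $C_2=C_2(n,p)$ large. We construct bi-Lipschitz homeomorphisms $f_0=\mathrm{id},f_1,\dots,f_m$ of $\mathbb R^n$ such that
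$$\big|(1+u/m)^{-k}Df_k-I\big|\le(1+\eta/m)^k-1 . \tag{11}$$

Given $f_k$, (11) shows that $f_k^{-1}$ is $2$-quasiconformal if $\eta$ is small. By invariance, (2) and Lemma 1, there is a Lipschitz map $v$ with
$$|Dv-(u\circ f_k^{-1})I|\le\eta/2 .$$
Since $\operatorname{Lip}v\le m/2$, the map $f_{k+1}=(\mathrm{id}+v/m)\circ f_k$ is a bi-Lipschitz homeomorphism. Its derivative is
$$Df_{k+1}=(1+u/m)(I+Q_k/m)Df_k,\qquad|Q_k|\le\eta .$$
This gives (11) for $k+1$. Since $(1+u/m)^m\to e^u$ uniformly, $f_m$ satisfies (10) for large $m$.

For general $u$, mollify and truncate to get bounded continuous $u_i\to u$, a.e. and in $L^1_{\rm loc}$, with $[u_i]_p\le\varepsilon$. Then $\|u_i\|_{\rm BMO}\le C\varepsilon$. By John–Nirenberg, $e^{u_i}$ is bounded in $L^{4n}_{\rm loc}$, so $e^{u_i}\to e^u$ in $L^{2n}_{\rm loc}$.

The corresponding maps, normalized to fix $0$, are bounded in $W^{1,2n}_{\rm loc}$. A subsequence converges weakly and locally uniformly to a map $f$. Inequality (10) passes to the limit by convexity. In particular $f$ is nonconstant. A nonconstant locally uniform limit of uniformly quasiconformal maps of $\mathbb R^n$ is quasiconformal. ∎

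## References

[BCO] A. L. Baisón, A. Clop, J. Orobitg, *Beltrami equations with coefficient in the fractional Sobolev space $W^{\theta,2/\theta}$*, arXiv, July 2015.

[BZ] Y. Bi, J. Zhou, *Bi-Lipschitz regularity of 2-varifolds with the critical Allard condition*, arXiv:2212.03043.

[Bi] C. J. Bishop, *An $A_1$ weight not comparable with any quasiconformal Jacobian*, Contemp. Math. 432 (2007).

[BHS1] M. Bonk, J. Heinonen, E. Saksman, *The quasiconformal Jacobian problem*, Contemp. Math. 355 (2004).

[BHS2] M. Bonk, J. Heinonen, E. Saksman, *Logarithmic potentials, quasiconformal flows, and Q-curvature*, Duke Math. J. 142 (2008).

[BBM] J. Bourgain, H. Brezis, P. Mironescu, *$H^{1/2}$ maps with values into the circle: minimal connections, lifting, and the Ginzburg–Landau equation*, Publ. Math. IHÉS 99 (2004).

[Co] Ş. Costea, *Strong $A_\infty$-weights and scaling invariant Besov capacities*, Rev. Mat. Iberoam. 23 (2007).

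[DT] G. David, T. Toro, *Reifenberg parameterizations for sets with holes*, Mem. Amer. Math. Soc. 215 (2012).

[DPT] G. C. David, P. Pankka, J. T. Tyson, *The Heinonen–Semmes problems after thirty years*, arXiv:2510.19179.

[DV] G. C. David, V. Vellis, *Flatness, Menger curvature, and parametrization*, arXiv:2606.14013.

[HK] J. Heinonen, S. Keith, *Flat forms, bi-Lipschitz parametrizations, and smoothability of manifolds*, Publ. Math. IHÉS 113 (2011).

[HS] J. Heinonen, S. Semmes, *Thirty-three yes or no questions about mappings, measures, and metrics*, Conform. Geom. Dyn. 1 (1997).

[J] F. John, *On quasi-isometric mappings I*, Comm. Pure Appl. Math. 21 (1968).

[Ki] K. Kinneberg, *Lower bounds for codimension-one measure in metric manifolds*, Rev. Mat. Iberoam. 34 (2018).

[Ko] S. Kolasiński, *Geometric Sobolev-like embedding using high-dimensional Menger-like curvature*, Trans. Amer. Math. Soc. 367 (2015).

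[KYZ] P. Koskela, D. Yang, Y. Zhou, *Pointwise characterizations of Besov and Triebel–Lizorkin spaces and quasiconformal mappings*, Adv. Math. 226 (2011).

[MS] S. Müller, V. Šverák, *On surfaces of finite total curvature*, J. Differential Geom. 42 (1995).

[S1] S. Semmes, *Chord-arc surfaces with small constant I, II*, Adv. Math. 85 and 88 (1991).

[S2] S. Semmes, *On the nonexistence of bi-Lipschitz parameterizations and geometric problems about $A_\infty$-weights*, Rev. Mat. Iberoam. 12 (1996).

[T1] T. Toro, *Surfaces with generalized second fundamental form in $L^2$ are Lipschitz manifolds*, J. Differential Geom. 39 (1994).

[T2] T. Toro, *Geometric conditions and existence of bi-Lipschitz parameterizations*, Duke Math. J. 77 (1995).

[VS] J. Van Schaftingen, *A simple proof of an inequality of Bourgain, Brezis and Mironescu*, C. R. Math. Acad. Sci. Paris 338 (2004).

[W] Y. Wang, *Isoperimetric inequality, finite total Q-curvature and quasiconformal map*, arXiv:1004.0271.

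[Z] A. Zygmund, *Trigonometric Series*, Vol. I, Cambridge University Press.
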